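# A linear lifting theorem for $\ell_\infty/c_0$ under the Open Colouring Axiom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Todorcevic's Open Colouring Axiom (OCA) implies that every bounded operator on $\ell_\infty/c_0$ is the sum of an operator induced from $c_0$ and a locally null operator. It follows that every isomorphic embedding of $\ell_\infty/c_0$ into itself is somewhere trivial, and that $\ell_\infty(\ell_\infty/c_0)$ does not embed into $\ell_\infty/c_0$. This solves problems of Koszmider and Rodríguez-Porras and of Brech and Koszmider. The proof combines a norm-reduction argument with the uniformization method that Farah calls Biba's trick. Martin's Axiom is not used.

## 1. Introduction

Scalars are real, operators are bounded and linear, and embeddings are isomorphic embeddings. Put $Q=\ell_\infty/c_0=C(\mathbb N^*)$, with quotient map $\pi\colon\ell_\infty\to Q$.

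OCA is the following statement [16]: *every open graph on a separable metrizable space has an uncountable clique, or its vertex set is a countable union of independent sets.* It is consistent with ZFC and follows from the Proper Forcing Axiom (PFA).

Under OCA the homomorphisms into $\mathcal P(\mathbb N)/\mathrm{Fin}$ are well understood [17, 8, 4, 9]. The linear theory has lagged behind, because an operator need not preserve disjointness or respect coordinates, as is required in [4, 5]. We address two problems.

**The structure of operators.** Koszmider and Rodríguez-Porras [12] call an operator $T$ on $Q$ *somewhere trivial* if there are infinite $A,B\subseteq\mathbb N$, a bijection $\sigma\colon B\to A$ and $r\neq0$ such that
$$(T\pi f)|_B=r\,f\circ\sigma \pmod{c_0(B)}\qquad\text{for all }f\in\ell_\infty\text{ supported in }A.\tag{1}$$
Their "ultimate goal (not completely achieved)" was to prove from OCA and Martin's Axiom that every automorphism is somewhere trivial. They proved this for automorphisms with "no fountains" or "no funnels", and gave counterexamples under the Continuum Hypothesis (CH). They also found, in ZFC, automorphisms that do not lift to $\ell_\infty$. They left open whether forcing axioms give liftings modulo locally null operators.

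**Subspaces.** Under CH, $Q$ contains every Banach space of density at most $\mathfrak c$, and $Q\cong\ell_\infty(Q)$ by Drewnowski and Roberts [7]. Brech and Koszmider [1] proved that $\ell_\infty(Q)$ does not embed into $Q$ in the Cohen model. Under forcing axioms, the best result I know is Dow's [6]: PFA excludes embeddings of $\ell_\infty(Q)$ of one special kind, the extension operators from the closure of a noncompact cozero set of $\mathbb N^*$.

Brech and Koszmider [2, §1] record as open whether $\ell_\infty(Q)$ embeds into $Q$ under OCA. They note that no example was known to refute even the isometric universality of $Q$ under OCA. More recently, Koszmider and Rojek [13] showed that, consistently, every operator $c_0(\omega_1)\to Q$ extends to every superspace.

### New results

An operator $R$ on $c_0$ induces an operator $\widehat R$ on $Q$ by $\widehat R\pi=\pi R^{**}$. Let $P_A$ be multiplication by $\chi_A$ on $\ell_\infty$. Call an operator $S$ on $Q$ *small* if the ideal
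$$\mathcal N(S)=\{A\subseteq\mathbb N: S\pi P_A=0\}$$
is nonmeager in $\mathcal P(\mathbb N)$. A small operator is *locally null*: every infinite set has an infinite subset in $\mathcal N(S)$.

**Theorem A (OCA).** *Every operator on $Q$ has the form $\widehat R+S$, where $R$ is an operator on $c_0$ and $S$ is small. The operator $R$ is unique modulo compact operators.*

By the ZFC examples in [12], the summand $S$ cannot be omitted.

**Theorem B (OCA).** *Every embedding $T\colon Q\to Q$ is somewhere trivial, and the set $A$ in (1) can be found inside any given infinite set. Every copy of $Q$ in $Q$ contains a further copy that is complemented in $Q$.*

For an ideal $\mathcal I\supseteq\mathrm{Fin}$ on $\mathbb N$, let $c_{\mathcal I}$ consist of those $f\in\ell_\infty$ with $\{n:|f(n)|>\varepsilon\}\in\mathcal I$ for all $\varepsilon>0$.

**Theorem C (OCA).**

1. *For analytic $\mathcal I\supseteq\mathrm{Fin}$, the space $\ell_\infty/c_{\mathcal I}$ embeds into $Q$ if and only if $\mathcal I=\{A:A\setminus W\text{ is finite}\}$ for some $W\subseteq\mathbb N$.*
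2. *The space $\ell_\infty(Q)$ does not embed into $Q$. Hence $Q$ is not universal for Banach spaces of density $\mathfrak c$, and is not isomorphic to $\ell_\infty(X)$ for any $X$.*
3. *Every operator $\ell_\infty(\omega_1)\to Q$ vanishes on all but countably many unit vectors. Hence no embedding $c_0(\omega_1)\to Q$ extends to $\ell_\infty(\omega_1)$.*

**Theorem D (OCA).** *The small operators form a closed two-sided ideal of $\mathcal B(Q)$, and the quotient is the Calkin algebra $\mathcal B(c_0)/\mathcal K(c_0)$. The Fredholm index gives a continuous homomorphism from the invertible group of $\mathcal B(Q)$ onto $\mathbb Z$. The shift on $Q$ has no $n$-th root for $n\ge2$ and is not similar to its inverse.*

Under CH the shift is similar to its inverse, by Brian's theorem [3] that the two are conjugate as automorphisms of $\mathcal P(\mathbb N)/\mathrm{Fin}$. We do not decide whether $Q$ is primary under OCA.

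### Method

Sections 3 and 4 produce local liftings. Where an operator nearly attains its norm, it nearly respects restrictions, and a colouring in the style of Veličković [17] applies. With the Kalton–Roberts theorem, this lets us subtract a matrix and reduce the norm by a fixed factor on a smaller set. Iteration gives exact local liftings.

Section 5 glues these liftings by Biba's trick [4, 9]. In the corresponding argument with conflicts on intervals, [9] uses Martin's Axiom for $\sigma$-linked posets. We replace that step by a second application of OCA.

## 2. Preliminaries

We identify $n$ with $\{0,\dots,n-1\}$. Intervals are finite and nonempty unless written $[k,\infty)$. Finite sets are *successive* if each lies entirely below the next.

### Matrices and measures

A *matrix* is a bounded sequence $M=(M_i)$ of rows $M_i\in\ell_1$. It acts on $\ell_\infty$ with norm $\|M\|=\sup_i\|M_i\|_1$.

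We identify operators on $c_0$, and their second adjoints, with the matrices whose columns tend to $0$. Such an operator is compact exactly when $\|M_i\|_1\to0$. After a compact perturbation, an operator on $c_0$ is *locally finite*, meaning that all rows and columns have finite support. To see this, truncate row $i$ to $[l(i),r(i))$, where $l(i)\to\infty$ slowly and $r(i)\to\infty$ quickly.

**Lemma 2.1.** *For every matrix, $\|\pi M\|=\limsup_i\|M_i\|_1$.*

*Proof.* Only $\ge$ needs proof. Choose a subsequence of rows $M_{i_j}$ whose norms tend to the limsup and which converges coordinatewise to some $v\in\ell_1$. Given $\varepsilon>0$, fix $n$ with $\|v|_{[n,\infty)}\|_1<\varepsilon$.

After thinning, there are successive intervals $I_j\subseteq[n,\infty)$ such that $M_{i_j}$ has mass less than $2\varepsilon$ on $[n,\infty)\setminus I_j$. Let $f$ be the sign of $v$ below $n$, the sign of $M_{i_j}$ on $I_j$, and $0$ elsewhere. Then $M_{i_j}f\ge\|M_{i_j}\|_1-4\varepsilon-o(1)$. ∎

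For $T\colon\ell_\infty\to Q$ put
$$\mathcal J(T)=\{A: TP_A=\pi M\text{ for some matrix }M\}.$$
This is an ideal containing the finite sets. By Lemma 2.1, a witness $M$ for $A$ can be *normalized*: $M=MP_A$, $\|M\|\le\|TP_A\|$, and all rows are rational and finitely supported.

For $p\in\mathbb N^*$ let $T_p(f)=(Tf)(p)$ and $M_p=(\pi M)_p$. We regard these functionals as finitely additive measures on $\mathcal P(\mathbb N)$, with total variations $|T_p|$ and $|M_p|$. Then
$$\|TP_B\|=\sup_{p\in\mathbb N^*}|T_p|(B).$$

We use the following theorem.

**Kalton–Roberts theorem [10].** *Suppose a real function $h$ on an algebra of sets satisfies $h(\emptyset)=0$ and $|h(s\cup t)-h(s)-h(t)|\le\varepsilon$ for disjoint $s,t$. Then some finitely additive $\nu$ satisfies $|h-\nu|\le45\varepsilon$.*

### Category

A *cylinder* is a set $\{C\subseteq\mathbb N:C\cap n=t\}$ with $t\subseteq n$. Besides the Baire and Kuratowski–Ulam theorems, we use three standard facts [11, 15].

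* **(C1)** If $G\subseteq\mathcal P(\mathbb N)$ is comeager, there are disjoint intervals $I_n$ and sets $w_n\subseteq I_n$ such that $C\in G$ whenever $C\cap I_n=w_n$ for infinitely many $n$.
* **(C2)** If $\mathcal F\subseteq\mathcal P(\mathbb N)$ is nonmeager and $(s_n)$ is a sequence of disjoint finite sets, some member of $\mathcal F$ includes infinitely many $s_n$. For ideals this property characterizes nonmeagerness. In particular, the intersection of two nonmeager ideals is nonmeager.
* **(C3)** Images and preimages of comeager sets under continuous open surjections between Polish spaces are comeager. This applies to maps $F^{\mathbb N}\to F'^{\mathbb N}$ induced by surjections $F\to F'$ of finite sets.

### Trees

For distinct $x,y\in2^{\mathbb N}$, let $x\wedge y$ be their longest common initial segment and let $\Delta(x,y)$ be its length.

A *tree system* is a family $(J_s)_{s\in2^{<\mathbb N}}$ of pairwise disjoint, possibly empty, finite subsets of $\mathbb N$. Put
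$$J[x]=\bigcup_nJ_{x|n},\qquad J[X]=\bigcup_{x\in X}J[x].$$
If $X$ and $Y$ are disjoint closed sets, then $J[X]\cap J[Y]$ is finite. For $x\ne y$, the set $J[x]\cap J[y]$ depends only on $x\wedge y$.

## 3. Norm reduction

Fix $\delta=10^{-5}$ and $\kappa=1-\delta/32$.

**Proposition 3.1 (OCA).** *Let $T\colon\ell_\infty\to Q$ have norm at most $1$, and let $(K_u)$ be a tree system. All but countably many $x\in2^{\mathbb N}$ have the following property. For every sequence $(B_l)_{l\in\mathbb N}$ of pairwise disjoint subsets of $K[x]$, there are $l$ and a matrix $M$ with*
$$\|M\|\le1,\qquad \|(T-\pi M)P_{B_l}\|\le\kappa .$$

The proof occupies this section. Let $\Gamma=\mathbb Q\cap[-1,1]$, with the discrete topology. For each $C\subseteq\mathbb N$ choose $F(C)\in\Gamma^{\mathbb N}$ with $\pi F(C)=T\chi_C$. Say that $D\subseteq\mathbb N$ is *carried by* $B$ if
$$|T_p|(\mathbb N\setminus B)\le\delta\quad\text{for all }p\in\mathbb N^*\text{ with }D\in p .$$

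### Countably many Borel approximations

**Lemma 3.2.** *For all but countably many $x$, there are a comeager $G\subseteq\mathcal P(\mathbb N)$ and Borel maps $\theta_{k,i}\colon\mathcal P(\mathbb N)\to\Gamma$ $(k,i\in\mathbb N)$ with the following property. If $C\in G$ and $D$ is carried by $K[x]$, then for some $k$,*
$$|\theta_{k,i}(C)-F(C)(i)|\le3\delta\quad\text{for all }i\in D.\tag{2}$$

*Proof.* Let $\Omega$ be the set of triples $(x,C,D)$ with $x\in2^{\mathbb N}$, $C\subseteq\mathbb N$ and $D$ carried by $K[x]$. Topologize it by identifying $(x,C,D)$ with
$$(x,C,D,F(C))\in2^{\mathbb N}\times\mathcal P(\mathbb N)^2\times\Gamma^{\mathbb N}.$$
Join $(x,C,D)$ and $(x',C',D')$ if

* $x\ne x'$;
* $C$ and $C'$ agree on $K[x]\cap K[x']$; and
* $|F(C)(i)-F(C')(i)|>3\delta$ for some $i\in D\cap D'$.

This graph is open. Suppose it has an uncountable clique $H$, and put
$$C_\infty=\bigcup\{C\cap K[x]:(x,C,D)\in H\}.$$
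For each $(x,C,D)\in H$, the sets $C$ and $C_\infty$ agree on $K[x]$. Since $D$ is carried by $K[x]$, there is $n$ such that
$$|F(C)(i)-F(C_\infty)(i)|\le\tfrac32\delta\qquad(i\in D\setminus n).$$
Two distinct members of $H$ have the same $n$ and the same $F(C)|n$. They are not joined, a contradiction.

By OCA, $\Omega=\bigcup_k\Omega_k$ with each $\Omega_k$ independent. For $a\in\Gamma$ let
$$Y^x_{k,i,a}=\{C: F(C)(i)=a\text{ and }(x,C,D)\in\Omega_k\text{ for some }D\ni i\},$$
and let $O^x_{k,i,a}$ be the interior of its closure.

Fix $k,i,a,a'$ with $|a-a'|>3\delta$, and a cylinder $V$. At most one $x$ satisfies $V\subseteq O^x_{k,i,a}\cap O^x_{k,i,a'}$. Indeed, if $x\ne x'$ both do, shrink $V$ to a cylinder whose members all agree on $K[x]\cap K[x']$. This cylinder meets both $Y^x_{k,i,a}$ and $Y^{x'}_{k,i,a'}$, which gives an edge in $\Omega_k$.

Thus, for all but countably many $x$,
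$$O^x_{k,i,a}\cap O^x_{k,i,a'}\neq\emptyset\ \Longrightarrow\ |a-a'|\le3\delta\qquad\text{for all }k,i,a,a'.$$
Fix such an $x$. Let $\theta_{k,i}(C)$ be the first $a$, in a fixed enumeration of $\Gamma$, with $C\in O^x_{k,i,a}$. If there is none, let it be $0$. Let $G$ be the complement of the union of the nowhere dense sets $Y^x_{k,i,a}\setminus O^x_{k,i,a}$.

If $C\in G$, $(x,C,D)\in\Omega_k$ and $i\in D$, then $C\in O^x_{k,i,F(C)(i)}$. This gives (2). ∎

For the rest of the section, fix $x$, $G$ and $(\theta_{k,i})$ as in Lemma 3.2.

### Countably many affine approximations

For a countably infinite set $W$, let $\Pi(W)\cong3^W$ be the space of pairs of disjoint subsets of $W$. Fact (C3) applies to the three maps sending $(C,E)$ to $C$, to $E$ and to $C\cup E$.

**Lemma 3.3.** *Let $\alpha,\beta,\gamma\colon\mathcal P(W)\to\mathbb R$, with $\alpha$ Borel and countably valued. Suppose that*
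$$|\alpha(C)+\beta(E)-\gamma(C\cup E)|\le\varepsilon$$
*for comeager many $(C,E)\in\Pi(W)$. Then there are $c\in\mathbb R$ and a finitely supported $\nu\in\ell_1(W)$ such that $|\alpha(C)-c-\nu(C)|\le200\varepsilon$ for comeager many $C$.*

*Proof.* Some level set of $\alpha$ is nonmeager. So there are finite sets $s_0\subseteq L\subseteq W$ and a number $a_0$ such that $\alpha(s_0\cup z)=a_0$ for comeager many $z\subseteq W\setminus L$.

Choose a comeager $R\subseteq\Pi(W\setminus L)$ such that every $(z,w)\in R$ satisfies this equality and also
$$|\alpha(s\cup z)+\beta(t\cup w)-\gamma(s\cup t\cup z\cup w)|\le\varepsilon$$
for all disjoint $s,t\subseteq L$. Comparing $(s,t)$ with $(s\cup t,\emptyset)$ gives
$$|\alpha(s\cup z)+\beta(t\cup w)-\alpha(s\cup t\cup z)-\beta(w)|\le2\varepsilon.\tag{3}$$
Comparing (3) for $(s,t)$ and for $(\emptyset,t)$ gives
$$|\alpha(s\cup z)+\alpha(t\cup z)-\alpha(s\cup t\cup z)-\alpha(z)|\le4\varepsilon.\tag{4}$$
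Comparing (3) for $(\emptyset,t)$ and for $(\emptyset,s_0)$ gives
$$|\alpha(t\cup z)-a_0-\beta(t\cup w)+\beta(s_0\cup w)|\le4\varepsilon.$$
Hence, if $(z,w)$ and $(z',w)$ both lie in $R$, then
$$|\alpha(t\cup z)-\alpha(t\cup z')|\le8\varepsilon\qquad(t\subseteq L).\tag{5}$$

Apply (C3) to the space of triples $(z,z',w)$ with $w\cap(z\cup z')=\emptyset$, and to its projections onto $(z,w)$, $(z',w)$ and $(z,z')$. It shows that for comeager many $(z,z')$ there is $w$ with $(z,w),(z',w)\in R$. By Kuratowski–Ulam, fix $z'$ for which this holds for comeager many $z$.

By (4), the Kalton–Roberts theorem applies to $h(t)=\alpha(t\cup z')-\alpha(z')$ on $\mathcal P(L)$. It gives $\nu\in\mathbb R^L$ with $|h-\nu|\le180\varepsilon$. By (5), this $\nu$ and $c=\alpha(z')$ are as required. ∎

**Lemma 3.4.** *There are $c^k\in\ell_\infty$ and matrices $M^k$ with $\|M^k\|\le4$ $(k\in\mathbb N)$ with the following property. If $D$ is carried by $K[x]$, then for comeager many $C$ there is $k$ such that*
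$$|T_p(C)-M^k_p(C)-\lim\nolimits_pc^k|<\tfrac18\quad\text{for all }p\in\mathbb N^*\text{ with }D\in p.\tag{6}$$

*Proof.* Fix $k$ and a cylinder $V=\{C:C\cap n=t\}$. For each $i$ choose, if possible, a real $c_i$ and a finitely supported $M_i\in\ell_1([n,\infty))$ such that
$$|\theta_{k,i}(C)-c_i-M_i(C)|\le2000\delta\tag{7}$$
for comeager many $C\in V$. Otherwise put $c_i=0$ and $M_i=0$.

In either case $|c_i+M_i(s)|\le2$ for every $s$, so $|c_i|\le2$ and $\|M_i\|_1\le4$. As $k$ and $V$ vary we obtain countably many pairs $(c,M)$. We show that they suffice. Shrinking $G$ by a meager set, we may assume that each successful choice satisfies (7) for all $C\in G\cap V$.

Let $D$ be carried by $K[x]$. For $k,l,m,j\in\mathbb N$ consider the Borel set
$$R_{k,l,m,j}=\{(C,E)\in\Pi(\mathbb N):\ |\theta_{k,i}(C)+\theta_{l,i}(E)-\theta_{m,i}(C\cup E)|\le10\delta\ \text{ for all }i\in D\setminus j\}.$$
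Comeager many $(C,E)$ have both of the following properties:

* $C$, $E$ and $C\cup E$ belong to $G$;
* every $R_{k,l,m,j}$ that contains $(C,E)$ is comeager in a neighbourhood of $(C,E)$.

By (C3), it suffices to verify the conclusion for the first coordinate $C$ of such a pair.

Choose $k,l,m$ satisfying (2) for $C$, $E$, $C\cup E$ respectively. Since $F(C)+F(E)-F(C\cup E)\in c_0$, the pair lies in $R_{k,l,m,j}$ for some $j$. For some $n$, this set is comeager among the pairs that agree with $(C,E)$ below $n$.

For each $i\in D\setminus j$ apply Lemma 3.3 with $W=[n,\infty)$ and $\varepsilon=10\delta$, keeping the parts below $n$ fixed. It shows that the choice in (7) was successful for $k$, $i$ and the cylinder determined by $C\cap n$. The corresponding pair $(c,M)$ therefore satisfies
$$|F(C)(i)-c_i-M_i(C)|\le2003\delta\qquad(i\in D\setminus j).$$
As $2003\delta<1/8$, this gives (6). ∎

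### A single matrix

Let $(B_l)$ be pairwise disjoint subsets of $K[x]$.

**Lemma 3.5.** *There are $k$ and $l$ such that, for all $p\in\mathbb N^*$,*
$$|T_p|(B_l)>1-\delta/2\ \Longrightarrow\ |T_p-M^k_p|(B_l)\le\tfrac12 .$$

*Proof.* Suppose not. Reindex the sets $B_l$ as $B_{k,n}$ $(k,n\in\mathbb N)$. For each $k,n$ choose $p=p_{k,n}$ with
$$|T_p|(B_{k,n})>1-\delta/2,\qquad|T_p-M^k_p|(B_{k,n})>\tfrac12 .$$

We first find one carried set that belongs to all these ultrafilters. Choose $f_{k,n}$ of norm at most $1$, supported in $B_{k,n}$, with $T_{p_{k,n}}(f_{k,n})>1-\delta/2$. Let $f$ be the pointwise sum of all the $f_{k,n}$. Since $|T_{p_{k,n}}|(\mathbb N\setminus B_{k,n})<\delta/2$, we have $T_{p_{k,n}}(f)>1-\delta$.

Choose $h$ with $\pi h=Tf$, and put $D=\{i:h(i)>1-\delta\}$. Then $D$ belongs to every $p_{k,n}$. Moreover, $D\in p$ implies $|T_p|(K[x])\ge T_p(f)\ge1-\delta$. Since $\|T\|\le1$, the set $D$ is carried by $K[x]$.

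Let $G_D$ be the comeager set that Lemma 3.4 gives for $D$, and take $(I_n,w_n)$ for $G_D$ as in (C1). We construct $C\in G_D$ for which (6) fails for every $k$.

For $H\subseteq\mathbb N$ put
$$U(H)=\bigcup_{n\in H}\Big(I_n\cup\bigcup_kB_{k,n}\Big).$$
Among pairwise disjoint sets $H$, a given integer lies in $U(H)$ for at most two. So, given a bounded finitely additive measure $\lambda$, every infinite $H$ has an infinite subset $H'$ with $|\lambda|(U(H'))<1/8$.

Start with $C_{-1}=\emptyset$ and $H_0=\mathbb N$. At stage $k$ do the following.

1. Choose $m_k\in H_k$ different from $m_0,\dots,m_{k-1}$. Choose $n_k\in H_k$ such that $B_{k,n_k}$ misses the finite set $I_{m_0}\cup\dots\cup I_{m_k}$. With $p=p_{k,n_k}$, put $\lambda_k=T_p-M^k_p$ and $a_k=\lim_pc^k$.
2. Change $C_{k-1}$ on $I_{m_k}$ so that its trace there is $w_{m_k}$. Then change it on $B_{k,n_k}$ to obtain a set $C_k$ with $|\lambda_k(C_k)-a_k|>1/4$. This is possible because the values of $\lambda_k$ on subsets of $B_{k,n_k}$ form a set of diameter $|\lambda_k|(B_{k,n_k})>1/2$.
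3. Choose an infinite $H_{k+1}\subseteq H_k$ with $|\lambda_k|(U(H_{k+1}))<1/8$.

Each integer is affected at most twice, so $C=\lim_kC_k$ exists. We have $C\cap I_{m_k}=w_{m_k}$ for all $k$, so $C\in G_D$. Also $C\triangle C_k\subseteq U(H_{k+1})$, so $|\lambda_k(C)-a_k|>1/8$ for all $k$. This contradicts (6). ∎

*Proof of Proposition 3.1.* Take $k,l$ from Lemma 3.5. Put $t=\delta/16$ and $M=tM^k$. If $|T_p|(B_l)>1-\delta/2$, then
$$|T_p-M_p|(B_l)\le(1-t)|T_p|(B_l)+t\,|T_p-M^k_p|(B_l)\le1-t/2=\kappa .$$
Otherwise $|T_p-M_p|(B_l)\le1-\delta/2+4t\le\kappa$. ∎

## 4. Local liftings

**Theorem 4.1 (OCA).** *For every operator $T\colon\ell_\infty\to Q$ and every tree system $(J_s)$, there is $y$ with $J[y]\in\mathcal J(T)$. In particular, $\mathcal J(T)$ is nonmeager.*

*Proof.* Assume $\|T\|\le1$. We construct nonempty perfect sets $2^{\mathbb N}=X_0\supseteq X_1\supseteq\cdots$ and matrices $L^n$ with $\|L^n\|\le2\kappa^n$ such that
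$$T^{(n)}=\kappa^{-n}\Big(T-\pi\sum_{m<n}L^m\Big)P_{J[X_n]}$$
has norm at most $1$.

Suppose $X_n$ and $L^m$ $(m<n)$ are given. Since $X_n$ is homeomorphic to $2^{\mathbb N}\times2^{\mathbb N}$, there is a continuous surjection $e\colon X_n\to2^{\mathbb N}$ with perfect fibres.

For each $s$ that has an extension in $X_n$, let $u(s)$ be the longest string of length at most $|s|$ that is an initial segment of $e(y)$ for all $y\in X_n$ extending $s$. By uniform continuity, $|u(s)|\to\infty$ as $|s|\to\infty$. Hence the sets
$$K_u=\bigcup\{J_s:u(s)=u\}$$
form a tree system, and $J[e^{-1}(x)]\subseteq K[x]$ for every $x$.

Take $x$ as in Proposition 3.1 for $T^{(n)}$ and $(K_u)$. Choose pairwise disjoint nonempty perfect sets $Y_l\subseteq e^{-1}(x)$, and put
$$B_l=J[Y_l]\setminus\bigcup_{l'<l}J[Y_{l'}].$$
The proposition gives $l$ and $M$ with $\|M\|\le1$ and $\|(T^{(n)}-\pi M)P_{B_l}\|\le\kappa$.

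The set $E=J[Y_l]\setminus B_l$ is finite, so $T^{(n)}P_E=\pi N$ for a normalized matrix $N$. Then
$$X_{n+1}=Y_l,\qquad L^n=\kappa^n(MP_{B_l}+N)$$
satisfy the requirements.

For $y\in\bigcap_nX_n$ we get $TP_{J[y]}=\pi\big(\sum_nL^n\big)P_{J[y]}$. The last assertion follows from (C2), since any sequence of disjoint finite sets can be indexed by $2^{<\mathbb N}$. ∎

## 5. Uniformization

**Theorem 5.1 (OCA).** *For every operator $T\colon\ell_\infty\to Q$ there is a single matrix $M$ such that $TP_A=\pi MP_A$ for all $A\in\mathcal J(T)$.*

### Two combinatorial lemmas

The first lemma uses Moore's device [14] of applying OCA to a product with an auxiliary Polish space. The second is a form of the lemma of Roberts used in [9].

**Lemma 5.2 (OCA).** *Let $Z\subseteq2^{\mathbb N}$ be uncountable and let $b_0<b_1<\cdots$ be natural numbers. There is an uncountable $Z'\subseteq Z$ such that $\{a|b_j:a\in Z'\}$ has at most $2^j$ elements for every $j$.*

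*Proof.* Join $(a,y)$ and $(a',y')$ in $Z\times2^{\mathbb N}$ if $a\ne a'$, $y\ne y'$ and $\Delta(a,a')\ge b_{\Delta(y,y')}$. This graph is open.

Suppose it is covered by independent sets $\Omega_k$. By the Baire theorem, for each $a$ there are $k$ and a string $u$ such that $\{y:(a,y)\in\Omega_k\}$ is dense among the extensions of $u$. Uncountably many $a$ share the same $k$ and $u$, and two of them satisfy $\Delta(a,a')\ge b_{|u|}$. Choosing suitable $y$ extending $u0$ and $y'$ extending $u1$ gives an edge in $\Omega_k$, a contradiction.

So there is an uncountable clique. Its members have distinct first coordinates, and on the clique $y|j$ determines $a|b_j$. Let $Z'$ be its projection to $Z$. ∎

**Lemma 5.3.** *Given $r$ sequences, each consisting of at least $rq$ successive intervals, one can select $q$ intervals from each so that all selected intervals are pairwise disjoint.*

*Proof.* Take the sequence whose $q$-th interval ends first, and select its first $q$ intervals. Discard that sequence and the first $q$ intervals of every other sequence. The remaining intervals lie above the selected ones. Continue by induction. ∎

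### Bounding the number of conflicts

Fix $T$ and put $\mathcal J=\mathcal J(T)$. For $A\in\mathcal J$ fix a normalized matrix $M^A$ with $TP_A=\pi M^A$. Define a seminorm on matrices by
$$\tau(M)=\lim_k\|MP_{[k,\infty)}\|.$$
By Lemma 2.1, the rows of $(M^A-M^B)P_{A\cap B}$ tend to $0$ in norm. Each row is summable, so
$$\tau\big((M^A-M^B)P_{A\cap B}\big)=0\qquad(A,B\in\mathcal J).\tag{8}$$
For every matrix $M$ and every nonmeager $\mathcal F\subseteq\mathcal P(\mathbb N)$,
$$\tau(M)=\sup_{A\in\mathcal F}\tau(MP_A).\tag{9}$$
Indeed, if $\tau(M)>\gamma$, there are successive intervals $I_j$ with $\|MP_{I_j}\|>\gamma$, and (C2) applies.

Fix $\varepsilon>0$. Say that $A,B\in\mathcal J$ *conflict on* an interval $I$ if
$$\|(M^A-M^B)P_{A\cap B\cap I}\|>\varepsilon .$$
Put $d_n(A)=(A\cap n,(M^A_i)_{i<n})$. Each $d_n$ has countable range. A conflict is witnessed by one row. So if $A$ and $B$ conflict on $I$, there is $n$ such that all $A',B'$ with $d_n(A')=d_n(A)$ and $d_n(B')=d_n(B)$ conflict on $I$.

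When applying OCA, we give $\mathcal J$ the separable metrizable topology generated by the fibres of the maps $d_n$. The word "nonmeager" still refers to $\mathcal P(\mathbb N)$.

**Lemma 5.4.** *There are a nonmeager $\mathcal X\subseteq\mathcal J$ and $N\in\mathbb N$ such that no two members of $\mathcal X$ conflict on each of $N$ successive intervals.*

*Proof.* We use the principle $\mathrm{OCA}^{\#}$ of [4], and derive the instance we need. Let $\Sigma_n$ be the countable discrete set of all sequences of $2^{2n+1}$ successive intervals in $[n,\infty)$. On $\mathcal J\times2^{\mathbb N}\times\prod_n\Sigma_n$, join $(A,a,\sigma)$ and $(A',a',\sigma')$ if $a\ne a'$ and, for $n=\Delta(a,a')$,

* $\sigma|(n+1)=\sigma'|(n+1)$, and
* $A$ and $A'$ conflict on every interval of $\sigma(n)$.

This graph is open. We claim that it has no uncountable clique.

Suppose it has one. Its members have distinct second coordinates, so write it as $\{(A_a,a,\sigma_a):a\in Z\}$. The value $\sigma_a(n)$ depends only on $a|n$; call it $\rho(a|n)$. Choose $0=b_0<b_1<\cdots$ such that the intervals of $\rho(u)$ lie below $b_{j+1}$ whenever $|u|<b_j$. Take $Z'$ from Lemma 5.2, and put
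$$S_j=\{a\wedge a': a\ne a'\text{ in }Z',\ b_j\le\Delta(a,a')<b_{j+1}\}.$$
Then $|S_j|\le2^{j+1}$. For $u\in S_j$, the sequence $\rho(u)$ has at least $2^{2j+1}$ intervals, all inside $[b_j,b_{j+2})$.

By Lemma 5.3, for each $j$ there are pairwise disjoint intervals $I(u,v)\in\rho(u)$, indexed by $u\in S_j$ and binary strings $v$ of length $j$. Put $J_v=\bigcup_{u\in S_j}I(u,v)$.

The sets $J_v$ with $|v|$ even form a tree system, once the odd levels are filled with empty sets. The same holds with even and odd exchanged. Apply Theorem 4.1 to both systems and take the union of the two resulting sets. This gives $E\in\mathcal J$ that includes an interval of $\rho(u)$ for every $u\in\bigcup_jS_j$.

By (8), for each $a\in Z'$ there is $k$ with
$$\|(M^{A_a}-M^E)P_{(A_a\cap E)\setminus k}\|\le\varepsilon/2 .$$
Choose distinct $a,a'\in Z'$ with the same $k$ and with $\Delta(a,a')\ge k$. Some interval of $\rho(a\wedge a')$ is included in $E\setminus k$. By the triangle inequality, $A_a$ and $A_{a'}$ do not conflict on it. This contradiction proves the claim.

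By OCA, the graph is covered by independent sets $\Omega_k$. By the Baire theorem, for each $A\in\mathcal J$ there are $k$, $n$, a binary string $u$ of length $n$ and $\xi\in\prod_{m<n}\Sigma_m$ such that $\{(a,\sigma):(A,a,\sigma)\in\Omega_k\}$ is dense among the extensions of $(u,\xi)$. Since $\mathcal J$ is nonmeager, one choice of $(k,n,u,\xi)$ works for all $A$ in a nonmeager set $\mathcal X$.

If $A,A'\in\mathcal X$ conflicted on all intervals of some $\eta\in\Sigma_n$, then suitable extensions of $(u0,\xi^\frown\eta)$ and $(u1,\xi^\frown\eta)$ would give an edge in $\Omega_k$. So $N=n+2^{2n+1}$ works. ∎

### Biba's trick

**Lemma 5.5.** *There is a matrix $L$ with $\tau((M^A-L)P_A)\le\varepsilon$ for all $A\in\mathcal J$.*

*Proof.* Consider the numbers $m$ for which there are $m$ successive intervals and nonmeager sets $\mathcal F_0,\mathcal F_1\subseteq\mathcal X$ such that every $A\in\mathcal F_0$ conflicts with every $B\in\mathcal F_1$ on each of these intervals. The number $0$ qualifies, and every such $m$ is less than $N$. Take the largest $m$, with its witnesses, and let $k$ lie above the intervals.

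For $e=0,1$ let $\mathcal F_e'$ consist of those $A\in\mathcal F_e$ for which
$$\{A'\in\mathcal F_e:d_n(A')=d_n(A)\}$$
is nonmeager for every $n$. Since each $d_n$ has countable range, $\mathcal F_e\setminus\mathcal F'_e$ is meager. So $\mathcal F'_e$ is nonmeager.

No $A\in\mathcal F'_0$ conflicts with any $B\in\mathcal F'_1$ on an interval in $[k,\infty)$. Otherwise, for large $n$, their $d_n$-classes in $\mathcal F_0$ and $\mathcal F_1$ would witness $m+1$.

The set $\mathcal F'_1$ is dense in some cylinder. After increasing $k$, we can therefore choose $B_n\in\mathcal F'_1$ with $[k,n)\subseteq B_n$ for every $n>k$. Let $L$ be an entrywise limit of a subsequence of $(M^{B_n})$. Then $\|L\|\le\|T\|$, and the absence of conflicts gives
$$\|(M^A-L)P_{A\setminus k}\|\le\varepsilon\qquad(A\in\mathcal F'_0).$$

Now let $B\in\mathcal J$ be arbitrary. By (9) and (8),
$$\tau\big((M^B-L)P_B\big)=\sup_{A\in\mathcal F'_0}\tau\big((M^B-L)P_{A\cap B}\big)=\sup_{A\in\mathcal F'_0}\tau\big((M^A-L)P_{A\cap B}\big)\le\varepsilon .\qquad∎$$

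*Proof of Theorem 5.1.* Let $L^j$ be given by Lemma 5.5 for $\varepsilon=2^{-j}$. By (9) applied to $\mathcal J$, we have $\tau(L^{j+1}-L^j)<2^{1-j}$. Choose $k_j$ with $\|(L^{j+1}-L^j)P_{[k_j,\infty)}\|\le2^{1-j}$, and put
$$L=L^0+\sum_j(L^{j+1}-L^j)P_{[k_j,\infty)}.$$
Then $\tau(L-L^j)\to0$, so $\tau((M^A-L)P_A)=0$ for all $A\in\mathcal J$. Thus $S=T-\pi L$ satisfies
$$\lim_k\|SP_{A\setminus k}\|=0\qquad(A\in\mathcal J).\tag{10}$$

By (10) and (C2), the supremum of $\|SP_I\|$ over intervals $I\subseteq[k,\infty)$ tends to $0$ as $k\to\infty$. So $\mathbb N$ can be partitioned into intervals $E_j$ with $\sum_j\|SP_{E_j}\|<\infty$. Choose normalized matrices $N^j$ with $\pi N^j=SP_{E_j}$, and put
$$M=L+\sum_jN^j.$$
Then $T-\pi M$ vanishes on finitely supported vectors, and $\tau(M-L)=0$. For $A\in\mathcal J$, (10) now gives
$$\|(T-\pi M)P_A\|=\lim_k\|(T-\pi M)P_{A\setminus k}\|=0.\qquad∎$$

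## 6. Proofs of the main theorems

### Theorem A

Let $T$ be an operator on $Q$, and apply Theorem 5.1 to $T\pi$ to obtain a matrix $R$. Finite sets belong to $\mathcal J(T\pi)$, so $\pi R$ vanishes on $c_0$. Thus $R$ is an operator on $c_0$. The operator $S=T-\widehat R$ satisfies $\mathcal N(S)\supseteq\mathcal J(T\pi)$, so it is small by Theorem 4.1.

For any operator $R$ on $c_0$, both the essential norm $\|R\|_e$ and $\tau(R)$ equal $\limsup_i\|R_i\|_1=\|\pi R\|$. Hence, for any small $S$, (9) gives
$$\|R\|_e=\sup_{A\in\mathcal N(S)}\|\pi RP_A\|\le\|\widehat R+S\|.\tag{11}$$
The small operators form a linear space by (C2). So (11) proves uniqueness. ∎

### Theorem B and Theorem C(1)

Let $\mathcal I\supseteq\mathrm{Fin}$ be analytic, and suppose $\ell_\infty/c_{\mathcal I}$ embeds into $Q$. Compose with the quotient map and rescale. This gives $T\colon\ell_\infty\to Q$ with
$$TP_A=0\quad(A\in\mathcal I),\qquad\|TP_A\|\ge1\quad(A\notin\mathcal I).\tag{12}$$
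Put $\mathcal J=\mathcal J(T)$ and take $M$ from Theorem 5.1. As above, $M$ is an operator on $c_0$, and we may assume it is locally finite. Let
$$W=\{n:\max_i|M_{in}|<\tfrac12\}.$$

*Claim: $\pi MP_W=0$.* Otherwise there is $0<\gamma\le1/4$ such that infinitely many rows have mass greater than $\gamma$ on $W$. By local finiteness, we can choose disjoint finite sets $s_j\subseteq W$ with $\|MP_{s_j}\|>\gamma$, such that the support of no row meets two of them. Shrink each $s_j$ to a minimal set with $\|MP_{s_j}\|>\gamma$. Then $\|MP_{s_j}\|\le\gamma+1/2\le3/4$.

By (C2), the union $A$ of infinitely many $s_j$ belongs to $\mathcal J$. Lemma 2.1 gives $\gamma\le\|TP_A\|\le3/4$. This contradicts (12) and proves the claim.

By the claim and (12), the analytic ideal $\{A:A\cap W\in\mathcal I\}$ includes $\mathcal J$. It is nonmeager and invariant under finite changes, hence comeager. It therefore contains some set together with its complement. So $W\in\mathcal I$.

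Now let $A_0$ be an infinite set disjoint from $W$. By local finiteness and compactness, we can choose distinct $n_j\in A_0$ and rows $i_j$ such that

* the support of no row contains two of the $n_j$, and
* $|M_{i_jn_j}|\ge1/2$ and $M_{i_jn_j}\to r$ for some $r$.

Passing to a subsequence, we may assume $A=\{n_j:j\in\mathbb N\}\in\mathcal J$. For $f$ supported in $A$ we then have
$$Tf=\pi Mf,\qquad(Mf)(i_j)=M_{i_jn_j}f(n_j).\tag{13}$$
In particular $A_0\notin\mathcal I$. So $\mathcal I=\{A:A\setminus W\text{ is finite}\}$. Conversely, for such an ideal $\ell_\infty/c_{\mathcal I}$ is either $\{0\}$ or isometric to $Q$. This proves C(1).

If $\mathcal I=\mathrm{Fin}$, then $W$ is finite. So (13) gives (1), with $B=\{i_j:j\in\mathbb N\}$ and $\sigma(i_j)=n_j$, inside any prescribed infinite set.

For the last assertion of Theorem B, define $Ug\in\ell_\infty$ by $(Ug)(n_j)=g(i_j)/r$ and $Ug=0$ off $A$. By (13), the map $\pi g\mapsto TUg$ is a well-defined projection of $Q$ onto $TP_A(\ell_\infty)$. This subspace is isomorphic to $Q$ and lies in the range of the embedding. ∎

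### Theorem C(2)

We have $\ell_\infty(Q)\cong\ell_\infty(\mathbb N^2)/c_{\mathcal I}$, where $\mathcal I$ is the Borel ideal of sets all of whose vertical sections are finite. This ideal is not generated over the finite sets by a single set. By C(1), $\ell_\infty(Q)$ does not embed into $Q$, and its density is $\mathfrak c$. Finally, $Q\cong\ell_\infty(X)$ would imply $\ell_\infty(Q)\cong\ell_\infty(\ell_\infty(X))\cong Q$. ∎

### Theorem C(3)

Suppose $V\colon\ell_\infty(\omega_1)\to Q$ is nonzero on uncountably many unit vectors $e_\alpha$. Then $\|Ve_\alpha\|$ is bounded away from $0$ on an uncountable set $Z_0$. So the infimum of $\|V|_{\ell_\infty(Z)}\|$ over uncountable $Z\subseteq Z_0$ is positive. Choose $Z$ nearly attaining it, and rescale, so that
$$\|V|_{\ell_\infty(Z)}\|=1,\qquad\|V|_{\ell_\infty(Z')}\|>\kappa\quad\text{for all uncountable }Z'\subseteq Z .$$
Fix $X\subseteq2^{\mathbb N}$ of size $\aleph_1$. Splitting $Z$ into $\aleph_1$ uncountable pieces, we obtain disjointly supported norm-one vectors $f_{x,l}\in\ell_\infty(Z)$, for $x\in X$ and $l\in\mathbb N$, with $\|Vf_{x,l}\|>\kappa$.

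Let $(K_u)$ be a tree system of singletons. Partition each $K[x]$ into infinite sets $B_{x,l}$, and choose free ultrafilters $\mathcal U_{x,l}\ni B_{x,l}$. Using pointwise sums, define
$$Tg=V\Big(\sum_{x,l}\big(\lim\nolimits_{\mathcal U_{x,l}}g\big)f_{x,l}\Big)\qquad(g\in\ell_\infty).$$
Then $\|T\|\le1$. Proposition 3.1 gives $x\in X$, $l$ and a matrix $M$ with $\|(T-\pi M)P_{B_{x,l}}\|\le\kappa$.

The sets $B_{x',l'}$ are almost disjoint. So $Tg=(\lim_{\mathcal U_{x,l}}g)\,Vf_{x,l}$ for $g$ supported in $B_{x,l}$. Choose $h$ with $\pi h=Vf_{x,l}$, a sign $\epsilon$, a number $\kappa'>\kappa$ and an infinite set $D$ on which $\epsilon h>\kappa'$. For $C\subseteq B_{x,l}$ it follows that
$$C\in\mathcal U_{x,l}\iff\liminf_{i\in D}\ \epsilon\,M_i\big(\chi_C-\chi_{B_{x,l}\setminus C}\big)>0 .$$
Thus a free ultrafilter is Borel, which is impossible. ∎

### Theorem D

The small operators clearly form a left ideal. By Theorem A, to see that they form a right ideal it suffices to show that $S\widehat R$ is small whenever $S$ is small and $R$ is locally finite.

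Let $(s_j)$ be disjoint finite sets, and let $t_j$ be the finite set of indices of rows of $R$ whose supports meet $s_j$. Each integer lies in only finitely many $t_j$. After passing to a subsequence, the $t_j$ are disjoint. By (C2), $\bigcup_{j\in H}t_j\in\mathcal N(S)$ for some infinite $H$. Then $\bigcup_{j\in H}s_j\in\mathcal N(S\widehat R)$. So $S\widehat R$ is small, again by (C2).

Consequently
$$\widehat R+S\longmapsto R+\mathcal K(c_0)$$
is a unital homomorphism of $\mathcal B(Q)$ onto $\mathcal B(c_0)/\mathcal K(c_0)$. It is contractive by (11), and its kernel consists of the small operators.

If $\widehat R+S$ is invertible, then $R$ is Fredholm, and $\operatorname{ind}R$ defines a continuous homomorphism from the invertible group to $\mathbb Z$. The right shift has index $-1$. This gives surjectivity. It also shows that the shift has no $n$-th root for $n\ge2$ and is not similar to its inverse. ∎

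## References

1. C. Brech and P. Koszmider, *$\ell_\infty$-sums and the Banach space $\ell_\infty/c_0$*, Fund. Math. 224 (2014); arXiv:1211.3173.
2. C. Brech and P. Koszmider, *An isometrically universal Banach space induced by a non-universal Boolean algebra*, Proc. Amer. Math. Soc. 144 (2016); arXiv:1505.04776.
3. W. Brian, *Does $\mathcal P(\omega)/\mathrm{fin}$ know its right hand from its left?*, arXiv preprint, 2024.
4. B. De Bondt, I. Farah and A. Vignati, *Trivial isomorphisms between reduced products*, Israel J. Math.
5. B. De Bondt and A. Vignati, *A metric lifting theorem*, arXiv:2411.11127.
6. A. Dow, *PFA and complemented subspaces of $\ell_\infty/c_0$*, available at webpages.charlotte.edu/~adow/primary.pdf.
7. L. Drewnowski and J. W. Roberts, *On the primariness of the Banach space $\ell_\infty/c_0$*, Proc. Amer. Math. Soc. 112 (1991), 949–957.
8. I. Farah, *Analytic quotients*, Mem. Amer. Math. Soc. 148 (2000), no. 702.
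9. I. Farah, *Biba's trick, with applications*, arXiv preprint, December 2024.
10. N. J. Kalton and J. W. Roberts, *Uniformly exhaustive submeasures and nearly additive set functions*, Trans. Amer. Math. Soc. 278 (1983), 803–816.
11. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
12. P. Koszmider and C. Rodríguez-Porras, *On automorphisms of the Banach space $\ell_\infty/c_0$*, Fund. Math. 235 (2016); arXiv:1501.03466.
13. P. Koszmider and M. Rojek, *Almost disjoint families and some automorphic and injective properties of $\ell_\infty/c_0$*, arXiv:2509.22376.
14. J. T. Moore, *Some remarks on the Open Coloring Axiom*, Ann. Pure Appl. Logic 172 (2021), 102912.
15. M. Talagrand, *Compacts de fonctions mesurables et filtres non mesurables*, Studia Math. 67 (1980), 13–43.
16. S. Todorcevic, *Partition Problems in Topology*, Contemp. Math. 84, Amer. Math. Soc., 1989.
17. B. Veličković, *OCA and automorphisms of $\mathcal P(\omega)/\mathrm{fin}$*, Topology Appl. 49 (1993), 1–13.
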